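\documentclass{amsart}
\usepackage{amssymb,booktabs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Part}[1]{\par\vspace{1cm}\centerline{\bf #1}\addcontentsline{toc}{part}{\bf #1}\vspace{6mm}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}

\title[The Lorentz gas with infinite horizon]{Atomic decomposition and the Lorentz gas with infinite horizon in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We find the scaling limit of every periodic Lorentz gas with disjoint, positively curved scatterers, in any dimension and with no bound on the free flight. It is a nondegenerate Brownian motion. The scale is $\sqrt{t\log t}$ along the slabs that miss the scatterers, with an explicit covariance, and $\sqrt t$ in the remaining directions, as predicted by Sanders and Dettmann. The collision map is always exponentially mixing.
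\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\Part{I. INTRODUCTION.}

Arbieto and Smania \cite{AS} approached transfer operators through atomic decomposition, and Smania \cite{Sm} applied the method to a long list of expanding maps. Three features make an item of that list hard: an unbounded derivative, infinitely many branches with small images, and discontinuities in dimension larger than one. The first two are treated there on an interval, and the third for generic maps with finitely many branches.

We study a classical system that has the three features at once. In the periodic Lorentz gas a particle moves in $\R^d$ with unit speed and bounces off a periodic array of convex scatterers. The horizon is \emph{infinite} if there are arbitrarily long free flights. This is the case for disjoint equal balls centred at the points of $\Z^3$, whatever their radius.

We show that the motion at large scales is decided by the \emph{slabs}, that is, the maximal open regions between two parallel hyperplanes that miss all the scatterers. After rescaling, the path of the particle always converges to a nondegenerate Brownian motion (Theorem \ref{main}). The three possible scales are in Table 1. Along the slabs the covariance is
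\begin{equation}\label{sigma}
\Sigma=\frac{|B^{d-1}|}{|S^{d-1}|}\sum_H w_H\,\frac{|H|}{|\mathcal Q|}\,P_H .
\end{equation}
Here $H$ runs over the finitely many slabs in the torus, $w_H$ and $|H|$ are the width and the volume of $H$, $P_H$ is the orthogonal projection on the linear hyperplane parallel to $H$, and $|\mathcal Q|$ is the volume of the billiard table. Moreover $|B^{d-1}|$ is the volume of the unit ball of $\R^{d-1}$ and $|S^{d-1}|$ is the area of the unit sphere of $\R^d$. We also prove that the collision map is exponentially mixing (Theorem \ref{mixing}), for a class of observables that includes H\"older and Besov functions. There is no assumption on the horizon, on the size of the scatterers or on the complexity of the singularities.

\begin{table}[h]
\centering\small
\begin{tabular}{lll}
\toprule
Slabs & Example in $\R^3$ & Scale\\
\midrule
None & face-centred cubic, $\sqrt{2/3}\le D<1$ & $\sqrt t$\\
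All parallel & simple hexagonal, $\sqrt3/2\le D<1$ & $\sqrt{t\log t}$ along, $\sqrt t$ across\\
Not all parallel & cubic, $0<D<1$ & $\sqrt{t\log t}$\\
\bottomrule
\end{tabular}
\vspace{3mm}
\caption{The three regimes. The examples are balls of diameter $D$ centred on a lattice generated by its shortest vectors, which have length one. All of them have infinite horizon.}
\end{table}

In the plane these questions are well understood, by the work of Bunimovich and Sinai \cite{BS}, Young \cite{Yo}, Chernov \cite{Ch99}, Sz\'asz and Varj\'u \cite{SV}, and Chernov and Dolgopyat \cite{CD}. For $d\ge3$, B\'alint and T\'oth \cite{BT08} proved exponential mixing assuming a finite horizon and a bound on the complexity, which can grow exponentially \cite{BT12}. For $d\geq 3$ and infinite horizon, which is our concern, Sanders \cite{Sa} and Dettmann \cite{De} predicted the behaviour above. N\'andori, Sz\'asz and Varj\'u \cite{NSV} found the tail of a single free flight, and Marklof and T\'oth \cite{MT} proved superdiffusion after taking the Boltzmann--Grad limit. As far as we know the literature contains no rate of mixing and no limit theorem for a fixed configuration of this kind. See the surveys \cite{Sz,DL}.

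We do not use growth lemmas for unstable manifolds. We estimate sums of inverse Jacobians over branches instead (Part II). With infinite horizon a grazing collision hardly expands $d-2$ of the unstable directions, and it may be followed by any one of infinitely many long flights. The main point is that these two defects cancel, because a collision that hardly expands also hardly changes the direction of the particle (Proposition \ref{count}). The same count shows that two long flights rarely come close together (Proposition \ref{two}). In Part III we write the potential as a sum of atoms with nonnegative coefficients, as in \cite[Section 9]{Sm}, and this turns the billiard into a Markov renewal process. The theorems are in Part IV, and Part V compares our observables with the usual ones.

We do not treat overlapping scatterers. We give no rate of mixing for the flow, and we do not construct a space on which the transfer operator of the billiard itself is quasi-compact (see \cite[Problem 8.12]{DL}).

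\Part{II. THE MAIN INGREDIENTS.}

\section{Regular chains}

\subsection{The setting}\label{setting} Let $\Gamma$ be a lattice in $\R^d$, $d\ge2$. The \emph{scatterers} form a nonempty $\Gamma$-invariant family of pairwise disjoint compact convex bodies, finite modulo $\Gamma$. Their boundaries are $C^{2+\alpha}$, $\alpha\in(0,1]$, with positive definite second fundamental form $\mathrm{II}$. After a change of scale any two scatterers are at distance at least $2$. The table $\mathcal Q$ is their complement in $\R^d/\Gamma$. The letters $C$ and $\gamma$ denote positive constants that may change from line to line.

Let $\nn$ be the outer unit normal. By Blaschke's rolling theorems there is $\kappa\in(0,1)$ such that the principal curvatures are at least $\kappa$, a ball of radius $\kappa$ rolls freely inside each scatterer $O$, and
\begin{equation}\label{convex}
\langle \nn(q),q-q'\rangle\ge\kappa|q-q'|^2\quad\text{for } q\in\partial O,\ q'\in O.
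\end{equation}
The \emph{depth} of a point of $O$ is its distance to $\partial O$. Using the rolling ball we see that for $q\in \partial O$ and $|v|=1$
\begin{equation}\label{depth}
\text{the line } q+\R v \text{ contains a point of $O$ of depth at least }\kappa\langle v,\nn(q)\rangle^2/2.
\end{equation}
The collision space $M$ consists of the pairs $(q,v)$, modulo $\Gamma$, with $q$ on the boundary of a scatterer, $|v|=1$ and $c=\langle v,\nn(q)\rangle>0$. The collision map $T$ is defined almost everywhere and preserves the probability $d\mu=\mathrm{const}\cdot c\,dq\,dv$. If we identify $(q,v)$ with its oriented line, $\mu$ is a multiple of the measure $dp\,dv$, $p\in v^\perp$, on the space of lines. Let $K_\delta=\{c\ge\delta\}$.

\subsection{Chains} A \emph{word} of length $n$ is a sequence $(O_0,\dots,O_n)$ of scatterers with $O_k\ne O_{k+1}$, up to translation by $\Gamma$. Words of length one are \emph{symbols}, and a word is determined by its consecutive symbols.

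Given points $q_k\in O_k$, let $\tau_k=|q_{k+1}-q_k|$ and $v_k=(q_{k+1}-q_k)/\tau_k$. We say that $q=(q_k)$ is a \emph{chain} if at every interior time $k$
$$v_k-v_{k-1}=2c_k\nn(q_k),\qquad c_k\ge0,$$
where $q_k\in\partial O_k$ is required only if $c_k>0$. In that case we have a specular reflection and $c_k=\langle v_k,\nn(q_k)\rangle$. A chain ignores the scatterers that are not on its list. Chains with given endpoints exist: minimise $\sum\tau_k$ over $q_k\in O_k$. This point of view goes back to Burago, Ferleger and Kononenko \cite{BFK}. A limit of chains is a chain, so bi-infinite words have chains too.

At endpoints that lie on the boundary put $c_0=\langle v_0,\nn(q_0)\rangle$ and $c_n=-\langle v_{n-1},\nn(q_n)\rangle$. A chain is \emph{reflecting} if all the $c_k$, including these two, are positive. The \emph{clearance} $\rho_k$ is the smallest of $c_k$, $c_{k+1}$ and the distance from $[q_k,q_{k+1}]$ to the scatterers other than $O_k$ and $O_{k+1}$. A \emph{trajectory} is a chain with all $\rho_k>0$, that is, a billiard orbit without tangencies.

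Let $M^*$ be the set of $x\in M$ with a bi-infinite trajectory such that $\limsup c_k>0$ both as $k\to+\infty$ and as $k\to-\infty$. It has full measure. The symbol of the $k$-th flight of $x$ is $\omega_k(x)$.

For two chains $q,q'$ with the same scatterers let $\Delta q_k=q_k-q_k'$, $\Delta v_k=v_k-v_k'$ and
$$E_k^-=\langle\Delta v_{k-1},\Delta q_k\rangle,\qquad E_k^+=\langle\Delta v_k,\Delta q_k\rangle .$$
Note that $|E_k^\pm|\le C$. This is a nonlinear version of the monotone quadratic form of \cite{LW}.

\begin{lemma}\label{shadow} Let $\delta\in(0,1]$ and $\lambda=\lambda(\delta)=1+\kappa\delta$.
\begin{itemize}
\item[A.] $E_{k+1}^--E_k^+\ge|\Delta v_k|^2$ and $E_k^+-E_k^-\ge\kappa c_k|\Delta q_k|^2$. In particular a reflecting chain is the only chain with its scatterers and its endpoints.
\item[B.] If $c_k\ge\delta$ then $E_{k+1}^-\ge\lambda E_k^-$ and $E_{k-1}^+\le\lambda E_k^+$.
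\item[C.] If on each side of $k$ there are $j$ interior times $i$ with $c_i\ge\delta$, then
$$|\Delta v_{k-1}|^2+|\Delta v_k|^2+c_k|\Delta q_k|^2\le C\lambda^{-j}.$$
\end{itemize}
\end{lemma}
\begin{proof} We have $E_{k+1}^--E_k^+=\langle\Delta v_k,\tau_kv_k-\tau_k'v_k'\rangle=\frac12(\tau_k+\tau_k')|\Delta v_k|^2$ and
$$E_k^+-E_k^-=2c_k\langle\nn(q_k),q_k-q_k'\rangle+2c_k'\langle\nn(q_k'),q_k'-q_k\rangle .$$
So A follows from (\ref{convex}). If $c_k\ge\delta$ then
$$E_{k+1}^--E_k^-\ge\kappa\delta(|\Delta v_k|^2+|\Delta q_k|^2)\ge\kappa\delta E_k^+\ge\kappa\delta E_k^-,$$
and the other half of B is symmetric. In C we get $E_{k+1}^-\le C\lambda^{-j}$ and $E_{k-1}^+\ge-C\lambda^{-j}$ from B, and then we use A.
\end{proof}

\subsection{Moving the endpoints} We recall the standard linearisation (see \cite{BCST03}). An infinitesimal variation of a reflecting chain is a \emph{Jacobi field}: a vector $X(t)$ orthogonal to the velocity, affine in $t$ along each flight, such that at the time $t_k$ of the $k$-th collision
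$$X^+=\mathsf R_kX^-,\qquad \dot X^+=\mathsf R_k\dot X^-+\Theta_kX^+ .$$
Here $\mathsf R_k$ is the reflection in the tangent hyperplane at $q_k$, and for $\xi\in v_k^\perp$
\begin{equation}\label{theta}
\langle\Theta_k\xi,\xi\rangle=2c_k\,\mathrm{II}(\hat\xi,\hat\xi),\qquad \hat\xi=\xi-\langle\xi,\nn(q_k)\rangle v_k/c_k .
\end{equation}
The variation of $v_k$ is $\dot X$, and that of $q_k$ is $\hat\xi$ with $\xi=X^+$. Note that $|\xi|\le|\hat\xi|\le|\xi|/c_k$. All the eigenvalues of $\Theta_k$ are at least $\kappa c_k$, the largest lies in $[\kappa/c_k,C/c_k]$, and the others are at most $C$.

The symplectic form $\Omega(X,Y)=\langle\dot X,Y\rangle-\langle X,\dot Y\rangle$ does not depend on $t$, and $\mu$ is a multiple of its volume. The form $Q_t(X)=\langle X(t),\dot X(t)\rangle$ is nondecreasing in $t$, so $|X|^2$ is convex. In particular a Jacobi field that vanishes at both ends is zero, and $(q_0,v_0)\mapsto(q_0,q_n)$ is a local diffeomorphism on reflecting chains.

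\begin{lemma}\label{move} Let $q$ be a finite reflecting chain with all $c_k\ge\delta$. Let $q'$ be a chain with the same scatterers whose endpoints lie on the boundaries, within $\epsilon\le\delta/C$ of those of $q$. Then $c_k'\ge\delta/2$ and $|\Delta q_k|\le C\epsilon/\delta$ for every $k$. If all $\rho_k\ge\delta$ then $q'$ is a trajectory.
\end{lemma}
\begin{proof} Move the endpoints along the boundaries in unit time, with speed at most $C\epsilon$, and continue the chain through reflecting chains. The corresponding Jacobi field satisfies $|X|\le C\epsilon$ at both ends, hence everywhere. Since $\tau_k\ge2$, also $|\dot X|\le C\epsilon$. So $v_k$ and $c_k$ move with speed at most $C\epsilon$. Thus $c_k$ stays above $\delta/2$, $q_k$ moves with speed at most $C\epsilon/\delta$, and the continuation reaches the new endpoints. It ends at $q'$ by Lemma \ref{shadow}.A. If the distance from a flight to a third scatterer is smaller than $2$, it is attained at an interior point of the flight, so it changes with speed at most $\max|X|$. This gives the last claim.
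\end{proof}

\section{Regular potentials}

A \emph{front} along a reflecting chain is a sequence of nonnegative symmetric operators $B_k^-$ on $v_{k-1}^\perp$ and $B_k^+$ on $v_k^\perp$ with
\begin{equation}\label{front}
B_k^+=\mathsf R_kB_k^-\mathsf R_k+\Theta_k,\qquad B_{k+1}^-=\big(\tau_kI+(B_k^+)^{-1}\big)^{-1}.
\end{equation}
It describes the Jacobi fields with $\dot X=BX$. The recursion preserves the order of operators, and $B_{k+1}^-\le\tau_k^{-1}I$. The \emph{flat front} starts with $B_0^-=0$. The front $B^\bullet$ \emph{emitted from} $q_0$ starts with $B_1^{\bullet-}=\tau_0^{-1}I$. Their Jacobians are
$$J_n=\prod_{k=0}^{n-1}\det(I+\tau_kB_k^+),\qquad J_n^\bullet=\tau_0^{d-1}\prod_{k=1}^{n-1}\det(I+\tau_kB_k^{\bullet+}).$$
From now on $B$ is the flat front unless we say otherwise. By monotonicity $J_{n+m}\ge J_n\cdot J_m\circ T^n$. For fixed $q_0$ we have $c_n\,dq_n=J_n^\bullet\,dv_0$, so on the reflecting chains with a given word
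\begin{equation}\label{density}
d\mu=\mathrm{const}\cdot\frac{c_0c_n}{J_n^\bullet}\,dq_0\,dq_n .
\end{equation}

\begin{lemma}\label{dist} Let $q$ be a reflecting chain on $[0,n]$.
\begin{itemize}
\item[A.] $J_n\ge(\kappa c_0)^{d-1}J_n^\bullet$.
\item[B.] Suppose that all $c_k\ge\delta$, and that $q'$ is a reflecting chain with the same scatterers and all $|\Delta q_k|\le\eta\le\delta/C$. Then for each $k<n$ the values of $\log\det(I+\tau_kB_k^+)$ on the two chains differ by at most $Cn(\eta/\delta)^\alpha$.
\end{itemize}
\end{lemma}
\begin{proof} Since $\det(I+\tau_kB_k^+)=\det B_k^+/\det B_{k+1}^-$, we have
$$J_n=\frac{\det\Theta_0}{\det B_n^-}\prod_{k=1}^{n-1}\det\big(I+\Theta_k(\mathsf R_kB_k^-\mathsf R_k)^{-1}\big).$$
The same formula with $B^\bullet$, and without the factor $\det\Theta_0$, gives $J_n^\bullet$. The expression decreases when the front increases, and $B\le B^\bullet$. This proves A.

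For positive operators write $B\sim_tB'$ if $e^{-t}B\le B'\le e^tB$. This relation is preserved by sums and inverses. Let $t=C(\eta/\delta)^\alpha$. The directions, the normals, the $c_k$ and the $\tau_k$ of the two chains differ by $O(\eta)$. Identify $v_k^\perp$ with $(v_k')^\perp$ by a rotation that is $O(\eta)$-close to the identity. The two vectors $\hat\xi$ in (\ref{theta}) differ by at most $C(\eta/\delta)|\hat\xi|$, so $\Theta_k\sim_t\Theta_k'$. The two reflections differ by an isometry $U$ with $\|U-I\|\le C\eta$. For $k\geq1$ the condition number of $B_k^-$ is at most $C/\delta$ by (\ref{front}), so $U^{-1}B_k^-U\sim_tB_k^-$. By induction $B_k^+\sim_{C(k+1)t}(B_k')^+$, which gives B.
\end{proof}

Let $x\in M^*$. The flat fronts that start at time $-m$ increase with $m$ to a bi-infinite front. Let $g^{(m)}(x)$ and $g(x)$ be the values of $\det(I+\tau_0B_0^+)^{-1}$ for the former and for the latter. The function $g$ is our \emph{potential}. Put $g_n=\prod_{k=0}^{n-1}g\circ T^k$. By the bounds on $\Theta_0$ and by monotonicity,
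\begin{equation}\label{gbounds}
g\ge c_0\tau_0^{1-d}/C,\qquad c_0/(CJ_n^\bullet)\le g_n\le1/J_n .
\end{equation}

\begin{lemma}\label{forget} If $c_k\ge\delta$ for $j$ times $k\in[-m,0)$, then $|\log g^{(m)}-\log g|\le C\tau_0\lambda(\delta)^{-j}$.
\end{lemma}
\begin{proof} Any two fronts $B,\tilde B$ along the same chain satisfy
$$B_{k+1}^--\tilde B_{k+1}^-=(I+\tau_kB_k^+)^{-1}\,\mathsf R_k(B_k^--\tilde B_k^-)\mathsf R_k\,(I+\tau_k\tilde B_k^+)^{-1},$$
and the outer factors have norm at most $(1+\kappa c_k)^{-1}$. Moreover $\log\det(I+\tau_0B)$ is $d\tau_0$-Lipschitz on nonnegative operators.
\end{proof}

\section{Long flights}

We will use that
\begin{equation}\label{shell}
\parbox{0.8\textwidth}{the lines that pass within $r\le1$ of a given scatterer, and contain no point of depth larger than $r$ in it, have measure at most $Cr$.}
\end{equation}
Indeed, in each direction they form a shell of width $O(r)$ around the boundary of the projection of the scatterer.

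\begin{lemma}\label{long} The following holds.
\begin{itemize}
\item[A.] On every trajectory $\tau_0\le C\min\{c_0,c_1\}^{-2(d-1)}$.
\item[B.] There is a finite set $\mathcal N$ of primitive vectors of the dual lattice $\Gamma^*$ such that every open segment of length $t$ that misses the scatterers has its direction in
$$S_t=\{v\in S^{d-1}\colon |\langle v,\nu\rangle|\le C/t\text{ for some }\nu\in\mathcal N\}.$$
\item[C.] $\mu\{\rho_0<r\}\le Cr$.
\end{itemize}
\end{lemma}
\begin{proof} By (\ref{depth}) the line of the flight contains a point $p\in O_0$ of depth at least $\eta=\kappa c_0^2/2$. By Minkowski's theorem there is $z\in\Gamma\setminus\{0\}$ at distance smaller than $\eta$ from $\R v_0$, with $0\le\langle z,v_0\rangle\le C\eta^{1-d}$. The point $p+\langle z,v_0\rangle v_0$ is interior to $O_0+z$, so the flight ends before it. The same argument applies at the other end. This proves A.

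Choose a $\Gamma$-periodic trigonometric polynomial with positive mean that is negative outside the scatterers. Its average over the segment is negative. A frequency $\nu\ne0$ contributes at most $C/(t|\langle v,\nu\rangle|)$ to this average, and B follows.

For C note that $\mu\{c<r\}\le Cr$. A flight that passes within $r<1$ of a third scatterer $O$ lies on a line that misses $O$, and it is determined by $O$ and this line. There are finitely many $O$ modulo $\Gamma$, so (\ref{shell}) applies.
\end{proof}

\section{Sums over branches}

For a word $w$ of length $n$ let $[w]\subset M$ be the set of points whose first $n$ flights form a trajectory with word $w$. For $f\ge0$ and $t\ge1$ define
$$Z_n(f)=\sum_w\sup_{[w]}\frac f{J_n},\qquad Z_n^t(f)=\sum_w\int_{S_t}\ \sup_{[w]\cap\{v_n=v\}}\frac f{J_n\det B_n^+}\ dv,$$
with upper integrals, $\sup\emptyset=0$ and $J_0=1$. We identify sets with their indicator functions. By monotonicity of the fronts
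\begin{equation}\label{sub}
Z_{n+m}(f\cdot h\circ T^n)\le Z_n(f)Z_m(h),\qquad Z^t_{n+m}(f\cdot h\circ T^n)\le Z_n(f)Z^t_m(h).
\end{equation}
A point of $[w]$ is determined by $(q_0,q_n)$. So (\ref{density}) and (\ref{gbounds}) give, for $n\ge1$,
\begin{equation}\label{gibbs}
\int f\,d\mu\le C\sum_w\sup_{[w]\cap M^*}fg_n\le CZ_n(f).
\end{equation}

\subsection{Counting grazing branches}

\begin{proposition}\label{count} For $u\in S^{d-1}$ let $f_n^u=1_{\{|v_0-u|\le2c_0\}}\prod_{k=0}^{n-1}c_k^{-1/2}$. There is $C_1\ge 1$ such that for all $u$, $n\ge1$ and $t\ge1$
$$Z_n(f_n^u)\le C_1^n,\qquad Z^t_{n-1}(f_n^u)\le C_1^n/t .$$
The same bounds, multiplied by $C\delta^{1-d}$, hold for $1_{K_\delta}\prod_{k=0}^{n-1}c_k^{-1/2}$.
\end{proposition}
\begin{proof} Fix $O_0$, and fix powers of two with $\hat c_k\le c_k<2\hat c_k$ and $\hat\tau_k/2<\tau_k\le\hat\tau_k$. Define
$$r_{-1}=0,\qquad s_k=r_{k-1}+\kappa\hat c_k,\qquad r_k=\frac{s_k}{1+\hat\tau_ks_k}.$$
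By (\ref{front}) and induction $B_k^+\ge s_kI$ and $B_{k+1}^-\ge r_kI$. Since $B_k^+$ has an eigenvalue at least $\kappa/c_k$,
\begin{equation}\label{detlow}
\det(I+\tau_kB_k^+)\ge\frac{\hat\tau_k(1+\hat\tau_ks_k)^{d-2}}{C\hat c_k},\qquad\det B_k^+\ge\frac{s_k^{d-2}}{C\hat c_k}.
\end{equation}

We now sort the trajectories into classes. At step $k$ we choose a ball of radius $r_k$ that contains $v_k$, and then the scatterer $O_{k+1}$. Since $|v_k-v_{k-1}|=2c_k$ and $|v_0-u|\le2c_0$, the previous choices confine $v_k$ to a ball of radius $Cs_k$. Moreover $v_k\in S_{\hat\tau_k/2}$, and $r_k\ge\frac12\min\{s_k,1/\hat\tau_k\}$. So $C(1+\hat\tau_ks_k)^{d-2}$ balls of radius $r_k$ are enough. Since $r_k\le1/\hat\tau_k$, the choice of the ball puts $O_{k+1}$ within distance $C$ of a known segment of length $\hat\tau_k$. This leaves at most $C\hat\tau_k$ scatterers.

By (\ref{detlow}), the number of choices at step $k$, divided by the $k$-th factor of $J_n$ and multiplied by $c_k^{-1/2}$, is at most $C\hat c_k^{1/2}$. By Lemma \ref{long}.A there are at most $C\log(2/\hat c_k)$ values of $\hat\tau_k$ for each $\hat c_k$. The series $\sum\hat c^{1/2}\log(2/\hat c)$ over the powers of two $\hat c\le1$ converges, and the first bound follows.

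For the second bound only the last step $k=n-1$ changes. We make no choice there, and we integrate $v_k$ over the intersection of $S_t$ with a ball of radius $Cs_k$. Its area is at most $Cs_k^{d-2}/t$. By (\ref{detlow}) this step contributes $C\hat c_k^{1/2}/t$. For the last claim let $u$ run over a $\delta$-net of the sphere.
\end{proof}

Fix $c_*$ by $C_1c_*^{1/200}=e^{-2d}$, and let $K=K_{c_*}$ and $\lambda_*=\lambda(c_*)$. A time $k$ is \emph{strong} if $c_k\ge c_*$, and \emph{weak} otherwise. By Proposition \ref{count}
\begin{equation}\label{fewweak}
Z_n\big(K_\delta\cap\{\text{at least $n/100$ times in $[0,n)$ are weak}\}\big)\le C\delta^{1-d}e^{-2dn}.
\end{equation}

\subsection{Packing the other branches} The set $[w]$ may be extremely thin. However, if its collisions are not too grazing we can thicken it by ignoring the scatterers that it narrowly misses, and the thickened sets are still disjoint.

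\begin{proposition}\label{pack} Let $\delta\in(0,1]$ and $\mathcal S=\{c_k\ge\delta\text{ for }0\le k<n\}$.
\begin{itemize}
\item[A.] $Z_n(\mathcal S)\le(2n/\delta)^C$.
\item[B.] Fix $j$, $h\geq 2$ and $r\le\delta$. Let $\mathcal S'\subset\mathcal S$ be the set where $\rho_j<r$ and each of the intervals $(0,j)$ and $(j+1,n)$ has at least $h$ strong times. Then $Z_n(\mathcal S')\le(2n/\delta)^C(r+\lambda_*^{-h/2})$.
\end{itemize}
\end{proposition}
\begin{proof} By Lemma \ref{long}.A the last symbol takes at most $C\delta^{-C}$ values. So we can drop it and assume that $c_n\ge\delta$ as well. For each word $w$ that meets the set under consideration choose $x_w$ in the intersection such that $1/J_n(x_w)$ is at least half of the supremum. Let $\epsilon=(\delta/2n)^{C'}$ with $C'$ large, and move both endpoints of the trajectory of $x_w$ by at most $\epsilon$. By Lemmas \ref{move} and \ref{dist}.B we obtain reflecting chains with
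$$c_k'\ge\delta/2,\qquad|\Delta q_k|<\kappa\delta^2/8,\qquad J_n'\le2J_n(x_w).$$
Let $U_w^j\subset M$ be the set of their phase points $(q_j',v_j')$. Its measure does not depend on $j$, since $\Omega$ is preserved. By (\ref{density}) and Lemma \ref{dist}.A
$$\mu(U_w^j)\ge(\delta/2n)^C/J_n(x_w).$$

We claim that for fixed $j$ the sets $U_w^j$ are disjoint. Suppose that two of our chains, with different words, share a phase point. Reversing time if necessary, they leave some scatterer along the same ray towards different scatterers $O$ and $\tilde O$. Say that the ray meets $O$ first. By (\ref{depth}) the flight of the second chain contains a point of $O$ of depth at least $\kappa\delta^2/8$. The trajectory from which that chain was obtained then enters $O$, which is absurd. This proves the claim and A.

In B, Lemma \ref{shadow}.C gives $|\Delta q_j|,|\Delta q_{j+1}|\le\eta=C\delta^{-1/2}\lambda_*^{-h/2}$. By A we may assume $r+\eta<1$. The $j$-th flight of $x_w$ misses a third scatterer by less than $r$. So the lines in $U_w^j$ are as in (\ref{shell}), with $r+\eta$ in place of $r$, for one of the $C\delta^{-C}$ scatterers allowed by Lemma \ref{long}.A. Thus $\mu(\bigcup_wU_w^j)\le C\delta^{-C}(r+\eta)$.
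\end{proof}

\subsection{The pressure is zero, and negative near the singularities} A gap of this kind is the hypothesis of Buzzi and Maume-Deschamps \cite{BM} for piecewise expanding maps. Here we can prove it.

\begin{proposition}\label{zero} For all $\delta,\epsilon>0$ we have $Z_n(K_\delta)\le C_{\delta,\epsilon}e^{\epsilon n}$.
\end{proposition}
\begin{proof} Let $\ell_k=\log(1/c_k)$ and $\Lambda=2\log C_1$. By Proposition \ref{count} the set where $\sum_{k<n}\ell_k\ge\Lambda n$ contributes at most $C\delta^{1-d}$. Outside it
$$\sum_{L=1}^\infty\#\{k<n\colon\ell_k>L\}\le\Lambda n .$$
Fix integers $L_1\ge L_0\ge1+\log(1/\delta)$ with $\epsilon\sum_{L=L_0}^{L_1}1/L>\Lambda$. Each remaining trajectory has some $L\in[L_0,L_1]$ for which $D=\{k<n\colon\ell_k>L\}$ has at most $\epsilon n/L$ elements. For small $\epsilon$ there are at most $L_1e^{C\sqrt\epsilon n}$ pairs $(L,D)$. Fix one, and note that $0\notin D$.

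Attach to each maximal run of $D$ the time that precedes it. We get at most $|D|$ intervals, of total length at most $2|D|$. By Proposition \ref{count} one of length $m$ contributes at most $Ce^{dL}C_1^m$ in (\ref{sub}). The rest of $[0,n)$ consists of at most $|D|+1$ intervals, of lengths $n_i$, on which $c_k\ge e^{-L}$. By Proposition \ref{pack}.A each contributes at most $(2n_ie^L)^C$. Since $\log n_i\le\sqrt\epsilon\,n_i+\log(1/\epsilon)$, the logarithm of the product is at most
$$C(|D|+1)L+C\sum_i\log n_i\le C\sqrt\epsilon\,n+C_{\delta,\epsilon}.$$
As $\epsilon$ is arbitrary, this is enough.
\end{proof}

\begin{proposition}\label{gap} Given $\beta>0$, let $\mathcal E_n(\beta)\subset K$ be the set where one of the following holds.
\begin{itemize}
\item[i.] At least $n/100$ times in $[0,n)$ are weak.
\item[ii.] $c_k<e^{-\beta n}$ for some $k\in[0,n)$.
\item[iii.] $\rho_k<e^{-\beta n}$ for some $k\in[n/3,2n/3]$.
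\end{itemize}
Then $Z_n(\mathcal E_n(\beta))\le Ce^{-\gamma n}$, with constants that depend on $\beta$.
\end{proposition}
\begin{proof} We may assume that $n$ is large. Case i is (\ref{fewweak}). In case ii let $a$ be the last strong time before $k$, and let $b$ be the first strong time in $(k,n)$, or $b=n$ if there is none. By Proposition \ref{count} the interval $[a,b)$ contributes at most
$$CC_1^{b-a}c_*^{(b-a-2)/2}e^{-\beta n/2}\le Ce^{-\beta n/2}.$$
Proposition \ref{zero} applies to $[0,a)$ and $[b,n)$. So case ii contributes at most $C_\epsilon n^3e^{\epsilon n-\beta n/2}$.

This holds for every $\beta$. So in case iii we may assume that i fails and that $c_k\ge e^{-\beta'n}$ for all $k<n$, with $\beta'<\beta$ as small as we like. By Proposition \ref{pack}.B what is left is at most $n(2ne^{\beta'n})^C(e^{-\beta n}+\lambda_*^{-n/8})$.
\end{proof}

\Part{III. THE SYMBOLIC MODEL.}

\section{Atomic decomposition of the potential}

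For $m\ge1$ let $\cP^m$ be the partition of $M^*$ according to $(\omega_{-m},\dots,\omega_m)$. These nested partitions are our grid. A cell of $\cP^m$ is \emph{safe} if \emph{every chain} with its word has $\rho_0>0$ and $c_0\ge e^{-m}$. Children of safe cells are safe. Let $G_0=0$, and on $P\in\cP^m$ let $G_m=\inf_Pg$ if $P$ is safe and $G_m=0$ otherwise. Then $G_m$ increases with $m$ and $G_m\le g$. For $P\in\cP^m$ let $\pi(P)\ge0$ be the value of $G_m-G_{m-1}$ on $P$.

By Lemma \ref{shadow}.C and (\ref{gbounds}),
\begin{equation}\label{eventually}
\text{for every } x\in M^*\text{ there is } m \text{ with }\pi(\cP^m(x))>0 .
\end{equation}
We say that $x\in M^*$ is \emph{$m$-regular} if at most $m/10$ times in $[-m,m]$ are weak, $c_k\ge e^{-\beta m}$ for $|k|\le m$, and $\rho_0\ge e^{-\beta m}$. The next proposition fixes $\beta$.

\begin{proposition}\label{atoms} There is $\beta\in(0,1/2)$ such that for large $m$ the following holds.
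\begin{itemize}
\item[A.] If $x$ is $m$-regular then $\operatorname{diam}\cP^m(x)\le e^{-\beta m}$ and $G_m(x)\ge(1-e^{-\beta m})g(x)$.
\item[B.] The points that are not $m$-regular have measure at most $Ce^{-\beta m/2}$.
\end{itemize}
In particular $g=\sum_m\sum_{P\in\cP^m}\pi(P)1_P$ almost everywhere.
\end{proposition}
\begin{proof} By Lemma \ref{shadow}.C, every chain with the word of $\cP^m(x)$ satisfies
$$|\Delta q_k|+|\Delta v_k|\le\eta=C\lambda_*^{-m/6}e^{\beta m/2}\quad\text{for }|k|\le h=\lfloor m/2\rfloor .$$
For small $\beta$ this is much smaller than $e^{-\beta m}$, so the cell is safe and has the stated diameter. Let $y\in\cP^m(x)$. Lemma \ref{dist}.B gives $|\log g^{(h)}(x)-\log g^{(h)}(y)|\le Cm(\eta e^{\beta m})^\alpha$. By Lemmas \ref{forget} and \ref{long}.A, $|\log g^{(h)}-\log g|\le Ce^{2d\beta m}\lambda(c_*/2)^{-m/3}$ both at $x$ and at $y$. This proves A for small $\beta$. Part B follows from Lemma \ref{long}.C, together with (\ref{gibbs}) and (\ref{fewweak}) for $n=2m+1$ and $\delta=e^{-m}$.
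\end{proof}

\section{The renewal structure}

We choose one atom at random at each time. Random ranges of interaction were used in a similar way by Lalley \cite{La} and Berbee \cite{Be}. Pick $x$ with law $\mu$. Given $x$, pick independent \emph{marks} $m_k$, $k\in\Z$, with
$$\PP(m_k=m\mid x)=\pi(\cP^m(T^kx))/g(T^kx).$$
The probability $\PP$ is shift invariant. Fix a large integer $L$. A time $t$ is a \emph{cut} if $m_k\le L+|k-t|$ for every $k$.

\begin{proposition}\label{tail} If $L$ is large then $\PP(\text{no cut in }[0,n))\le Ce^{-\gamma n}$.
\end{proposition}
\begin{proof} For each $k$ with $m=m_k-1\ge L$ let $I_k=[a,b)$, where $a$ is the last strong time with $a\le k-m$ and $b$ is the first strong time with $b>k+m$. These exist almost surely by (\ref{fewweak}). Every time that is not a cut belongs to some $I_k$.

For $I=[a,b)$ of length $\ell>2L$, let $H_I$ be the event that $I=I_k$ for some $k$. It depends on $x$ and on the marks in $I$. Suppose that $T^ax\in K\setminus\mathcal E_\ell(\beta/3)$, and that the pair $(k,m)$ produces $I$. Then $I$ contains at least $\ell-2m-1$ weak times, so $m\ge0.49\ell$. It follows that $k-a\in[\ell/3,2\ell/3]$ and that $T^kx$ is $m$-regular. By Proposition \ref{atoms}.A, $\PP(m_k=m+1\mid x)\le e^{-\beta\ell/3}$. Hence in all cases
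$$\PP(H_I\mid x)\le F_\ell(T^ax)1_K(T^bx),\qquad F_\ell=1_{\mathcal E_\ell(\beta/3)}+\ell^2e^{-\beta\ell/3}1_K .$$
By Propositions \ref{zero} and \ref{gap} we have $Z_\ell(F_\ell)\le Ce^{-\gamma_1\ell}$, with constants that do not depend on $L$.

By (\ref{gibbs}), the probability that some $I_k$ longer than $n$ meets $[0,n)$ is exponentially small. If this does not happen and $[0,n)$ has no cut, a minimal subcover provides disjoint intervals $I^1,\dots,I^j\subset[-n,2n)$, of total length at least $n/2$, such that every $H_{I^i}$ occurs. Given $x$ these events are independent. The gaps between the intervals start at strong times. So by (\ref{gibbs}), (\ref{sub}) and Proposition \ref{zero} a given family has probability at most
$$Ce^{3\epsilon n}\prod_iC_\epsilon e^{-\gamma_1|I^i|}\le Ce^{3\epsilon n-\gamma_1n/4}\prod_iC_\epsilon e^{-\gamma_1|I^i|/2}.$$
The sum of the last product over all families is at most $(1+\sum_{\ell>2L}C_\epsilon e^{-\gamma_1\ell/2})^{3n}$. Take $\epsilon=\gamma_1/50$, and then $L$ so large that this is at most $e^{3\epsilon n}$.
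\end{proof}

If $t$ is a cut and all the marks have positive coefficients, then $c_k\ge e^{-L-|k-t|}$. By Lemma \ref{long}.A the word $u_t=(\omega_{t-L},\dots,\omega_{t+L})$ belongs to a fixed \emph{finite} set $\mathcal V$.

We define a graph with vertex set $\mathcal V$. An edge $e$ from $u$ to $u'$, of \emph{duration} $|e|=r\ge1$, consists of a word $(\omega_{-L},\dots,\omega_{r+L})$ that starts with $u$ and ends with $u'$, and of marks $m_0,\dots,m_{r-1}$, such that
\begin{itemize}
\item[-] the times $t\in[0,r]$ with $m_k\le L+|k-t|$ for all $0\le k<r$ are exactly $0$ and $r$,
\item[-] each $(\omega_{k-m_k},\dots,\omega_{k+m_k})$ is the word of a cell $P_k$ with $\pi(P_k)>0$.
\end{itemize}
Its weight is $\pi(e)=\prod_k\pi(P_k)$. Splitting a marked orbit at its cuts we get, almost surely, a bi-infinite path. By Poincar\'e recurrence it stays in one strongly connected component of the graph.

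\begin{proposition}\label{markov} Condition $\PP$ on the event that $0$ is a cut and the path lies in a given component $\mathcal G$ of positive probability. Then the edges form a stationary Markov chain on $\mathcal G$. The law of the next edge depends only on the current vertex, and every edge of $\mathcal G$ has positive probability.
\end{proposition}
\begin{proof} Take a bi-infinite path in $\mathcal G$ and a chain with the word that it spells. Every time is the centre of a safe word, so the chain is a trajectory. It has $c\ge e^{-L}$ at the start of each edge, so it comes from a point of $M^*$.

Now consider the paths in $\mathcal G$ of duration $n$ that spell a given word on $[-L,n+L]$. If there is one, it extends to a bi-infinite path, so some $x\in M^*\cap K_{e^{-L}}$ has this word. Summing over the marks, their total weight is at most $g_n(x)\le1/J_n(x)$. By Proposition \ref{zero}, the total weight of all the paths of duration $n$ in $\mathcal G$ is at most $C_\epsilon e^{\epsilon n}$.

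Hence the finite irreducible matrix $\mathsf M(z)_{uu'}=\sum_{e\colon u\to u'}\pi(e)z^{|e|}$ has spectral radius smaller than $1$ for $0<z<1$. The diagonal entries of its powers are then at most $1$, so by irreducibility its entries stay bounded as $z\to1$. Thus $\mathsf M(1)$ is finite and has Perron eigenvalue $\theta\le1$, with a positive eigenvector $h$. Let $\mathbb Q$ be the stationary Markov measure in which an edge $e\colon u\to u'$ is chosen with probability $\pi(e)h(u')/(\theta h(u))$. It is ergodic.

Given $x$, the marks of a path $e_1\dots e_j$ of duration $n$ have probability $\prod\pi(e_i)/g_n(x)$ if $x$ has the right word. So by the first inequality in (\ref{gibbs})
$$\PP(e_1\dots e_j)\le C\prod_i\pi(e_i)\le C\,\mathbb Q(e_1\dots e_j).$$
An invariant probability that is absolutely continuous with respect to an ergodic one is equal to it.
\end{proof}

Let $p$ be the greatest common divisor of the durations of the cycles of $\mathcal G$. There is a function $\phi$ from its vertices to $\Z/p\Z$ with $\phi(u')=\phi(u)+|e|$ on every edge $e\colon u\to u'$. The \emph{phase}
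$$\chi=(\mathcal G,\ \phi(u_t)-t)$$
does not depend on the cut $t$. It takes finitely many values, and the shift adds $1$ to its second coordinate.

If $x,y\in M^*$ lie on the same scatterer, their \emph{splice} is the sequence equal to $\omega_k(x)$ for $k<0$ and to $\omega_k(y)$ for $k\ge0$.

\begin{lemma}\label{hopf} Consider two marked orbits, over $x$ and $y$, each of which gives a bi-infinite path in a single component. If the splice of $x,y$ and the splice of $y,x$ are itineraries of points of $M^*$, then the two phases are equal. In particular $\chi$ is a function of $x$ alone.
\end{lemma}
\begin{proof} Choose a cut $t_0<-L$ of the first orbit and a cut $s_0>L$ of the second. Mark the splice with the marks of the first for $k\le t_0$, with those of the second for $k\ge s_0$, and with marks given by (\ref{eventually}) in between. All the coefficients are positive. Cuts $t$ of the first orbit far in the past, and cuts $s$ of the second far in the future, are cuts of the splice. So there is a path of duration $s-t$ from $u_t(x)$ to $u_s(y)$. The other splice gives a path between the components in the opposite direction. So the components coincide, and $\phi(u_s(y))=\phi(u_t(x))+s-t$. For the last claim take $y=x$.
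\end{proof}

\section{There is only one phase}

Ergodicity for $d\ge3$ goes back to Sinai and Chernov \cite{SC}. Their argument was completed for algebraic scatterers in \cite{BCST02}, and under a growth hypothesis in \cite{BBT}. To cover our setting we prove directly that $\chi$ is constant. We show that its level sets have locally finite perimeter, and then that their boundaries can have no normal vector.

\begin{proposition}\label{perimeter} The level sets of $\chi$ have locally finite perimeter in $M$.
\end{proposition}
\begin{proof} Fix $\delta$ and $\lambda=\lambda(\delta)$. In this proof the constants depend on $\delta$, and a \emph{visit} is a time $i$ with $c_i\ge\delta$. For $x\in K_\delta\cap M^*$ let $j_k$ be the number of visits in $(0,k]$ if $k\ge0$, and in $(k,0)$ if $k<0$. Call $x$ \emph{$r$-free} if $\rho_k\ge r\lambda^{-j_k/2}$ for every $k$. The pair $(x,k)$ is determined by $T^kx$, $j_k$ and whether $k\geq0$. So, as in the tail bound of \cite{SC}, the points of $K_\delta$ that are not $r$-free have measure at most
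$$2\sum_{j\ge0}\mu\{\rho_0<r\lambda^{-j/2}\}\le Cr .$$

We claim that if $C_2$ is large, $r$ is small, and $x,y\in K_\delta$ are $C_2r$-free and at distance at most $r$, then their splice is the itinerary of a point of $M^*$. Let $z$ be a chain with the spliced word. Since $E$ is bounded, Lemma \ref{shadow}.B gives $E_k^\pm(x,z)\ge0$ for $k\le0$ and $E_k^\pm(y,z)\le0$ for $k\ge0$. Put $a=|q_0^x-q_0^z|$ and $b=|v_0^y-v_0^z|$. By Lemma \ref{shadow}.A
\begin{align*}
\kappa\delta a^2+b^2&\le E_0^+(x,z)-E_0^+(y,z)\\
&=\langle v_0^x-v_0^y,q_0^x-q_0^z\rangle+\langle v_0^y-v_0^z,q_0^x-q_0^y\rangle\le r(a+b).
\end{align*}
So $a,b\le Cr$, and both $|E_0^+|$ are at most $Cr^2$. By Lemma \ref{shadow}.A and B, at the $j$-th visit $k\le0$ of $x$ we have
$$|\Delta q_k|+|\Delta v_{k-1}|+|\Delta v_k|\le Cr\lambda^{-j/2}.$$
In particular $c_k^z\ge\delta/2$. By Lemma \ref{move}, $z$ is a trajectory between any two consecutive visits if $C_2$ is large. The same holds in the future, with $y$ in place of $x$. This proves the claim.

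By Lemma \ref{hopf}, the pairs $(x,y)\in K_\delta^2$ at distance at most $r$ with $\chi(x)\ne\chi(y)$ have measure at most $Cr^{1+\dim M}$. So in a chart inside $K_\delta$, the mollifications at scale $r$ of the indicator of a level set have gradients that are locally bounded in $L^1$ as $r\to0$.
\end{proof}

Let $A$ be a level set of $\chi$. Write the derivative of $1_A$, taken with respect to the volume $\mu$, as $\Omega(X,\cdot)\,\sigma_A$. Here $\sigma_A$ is a Radon measure and $X$ is a Borel field of unit vectors, for the norm $|X|^2=|X(0^+)|^2+|\dot X(0^+)|^2$. We use two standard facts \cite[Chapters 2 and 3]{AFP}.
\begin{itemize}
\item[P1.] The measure $\sigma_A$ is carried by countably many $C^1$ hypersurfaces. On any $C^1$ hypersurface it is absolutely continuous with respect to area, and $\Omega(X,\cdot)$ vanishes on the tangent space $\sigma_A$-almost everywhere.
\item[P2.] If $F$ is a $C^1$ symplectic diffeomorphism between open sets that takes $A$ to $A'$, then $\sigma_{A'}(F(Y))=\int_Y|DF\cdot X|\,d\sigma_A$ for Borel subsets $Y$ of its domain.
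\end{itemize}

\begin{proposition}\label{onephase} There is only one component of positive probability, and for it $p=1$.
\end{proposition}
\begin{proof} We claim that $Q_1(X)\le0$ almost everywhere for $\sigma_A$, where the collision takes place at time $0$. There are three cases.

\noindent{\it Case i. The forward orbit has a first tangency, at time $t_*$.} These points lie on countably many $C^1$ hypersurfaces, defined by the tangency of the line of $T^kx$ with a given scatterer. The tangent space is $\{Y\colon\langle\nn,Y(t_*)\rangle=0\}$. This is the kernel of $\Omega(X_*,\cdot)$, where $X_*(t_*)=0$ and $\dot X_*(t_*)=\nn$. By P1, $X$ is almost everywhere a multiple of $X_*$, so $Q_1(X)\le Q_{t_*}(X)=0$.

\noindent{\it Case ii. There is no tangency, and for some $\delta$ the orbit starts in $K_\delta$ and returns to it infinitely often.} Let $n_j$ be the $j$-th return time. The proof of Lemma \ref{shadow}.B applies to Jacobi fields, so $|DT^{n_j}X|^2\ge\lambda(\delta)^{j-1}Q_1(X)$. The $j$-th return map is injective and $T$ permutes the level sets. By P2 the integral of $|DT^{n_j}X|$ over these points is at most $\sum_{A'}\sigma_{A'}(K_\delta)<\infty$ for every $j$. So $Q_1(X)\le0$ almost everywhere.

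\noindent{\it Case iii. There is no tangency and $c_k\to0$.} Let $N$ be a $C^1$ hypersurface whose tangent space at $x_0=(q,v)$ is the kernel of $\Omega(X,\cdot)$, with $Q_1(X)>0$. By P1 it is enough to show that the points of Case iii have zero area in $N$ near $x_0$.

Since $Q_1(X)>0$ there is a positive definite symmetric $\mathsf B_0$ with $\dot X(1)=\mathsf B_0X(1)$. The space $\{Y\colon\dot Y(1)=\mathsf B_0Y(1)\}$ is Lagrangian and contains $X$, so it is tangent to $N$. Foliate $N$ near $x_0$ by $C^1$ discs $W$ of dimension $d-1$ whose tangents and secants are close to this space. Two distinct lines of $W$, with directions $v',v''$, cross the hyperplane $q+v+v^\perp$ at points $p',p''$ with $\langle v'-v'',p'-p''\rangle>0$. If they have the same word $w$ of length $n$, it follows as in Lemma \ref{shadow}.A that $E_n^->0$. So $q_n$ is injective on $W\cap[w]$.

The Jacobian of $q_n$ on $W$ is at least $J_n/C$. To see this, let $Y_0$ be a matrix Jacobi field with $Y_0(t_n)=0$ and $\dot Y_0(t_n)$ an isometry. It is the front emitted backwards from $q_n$, so $\dot Y_0(1)=-\mathsf SY_0(1)$ with $0\le\mathsf S\le I$. Since $\Omega$ is constant, every matrix Jacobi field $Y$ satisfies
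$$|\det Y(t_n)|=|\det Y_0(1)|\cdot|\det(\mathsf SY(1)+\dot Y(1))| .$$
For the flat front the left side is $J_n$, and the last factor is bounded near $x_0$. For the tangent space of $W$ we can take $Y(1)=I$ and $\dot Y(1)$ close to $\mathsf B_0$. Then $\langle(\mathsf S+\dot Y(1))\xi,\xi\rangle\ge|\xi|^2/C$, so the last factor is bounded below.

Therefore a subset $\mathcal S$ of $W$ with $n$ regular flights has area at most $CZ_n(\mathcal S)$. By (\ref{fewweak}), for every $k_0$ the points of $W$ whose times $k\ge k_0$ are all weak have zero area. By Fubini's theorem this proves the claim.

Applying the claim to the time reversals of the level sets we get $Q_{-1}(X)\ge0$. But
$$Q_1(X)-Q_{-1}(X)=|\dot X^-|^2+\langle\Theta_0X^+,X^+\rangle+|\dot X^+|^2>0 .$$
So $\sigma_A=0$. The part of $M$ over one scatterer $O$ is connected, so $\chi$ has a constant value $\chi(O)$ on it. If there is a trajectory of one flight from $O$ to $O'$ then there is an open set of them, so $\chi(O')=\chi(O)+1$.

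Suppose that two components occur. Take a closest pair of scatterers in different components. The shortest segment between them meets no third scatterer, so it is a flight, which is a contradiction.

Finally take a line tangent to a scatterer $O''$, with a direction whose linear flow on the torus is minimal. It enters scatterers on both sides of the tangency, and so do all the nearby lines. Tangencies at two different points of a line are independent conditions, by the description in Case i. So after a perturbation that keeps the tangency with $O''$, the first scatterers $O$ and $O'$ met on the two sides are met transversally. Nearby lines give flights from $O$ to $O'$, from $O$ to $O''$ and from $O''$ to $O'$. Hence $1=2$ in $\Z/p\Z$.
\end{proof}

\Part{IV. THE LORENTZ GAS.}

\section{Exponential mixing}

For $d=2$ exponential mixing is due to Young \cite{Yo} if the horizon is finite, and to Chernov \cite{Ch99} if it is infinite. In the spirit of \cite{AS,Sm} we measure the regularity of an observable with the grid. For $s>0$ and $1\le p<\infty$ let $\cB^s_p$ be the space of functions with finite norm
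$$|f|_{\cB^s_p}=|f|_p+\sup_{m\ge1}e^{sm}|f-\EE(f\mid\cP^m)|_p .$$

\begin{theorem}\label{mixing} For every configuration as in Section \ref{setting} the following holds.
\begin{itemize}
\item[A.] If $A$ depends on $(\omega_k)_{k\le0}$ and $A'$ depends on $(\omega_k)_{k\ge n}$, then
$$|\mu(A\cap A')-\mu(A)\mu(A')|\le Ce^{-\gamma n}.$$
\item[B.] If $s>0$ and $1/p+1/p'<1$, there are $C,\gamma>0$ such that
$$\Big|\int f\cdot h\circ T^n\,d\mu-\int f\,d\mu\int h\,d\mu\Big|\le Ce^{-\gamma n}|f|_{\cB^s_p}|h|_{\cB^s_{p'}} .$$
\end{itemize}
\end{theorem}
\begin{proof} Fix a vertex $u_*$ of the component $\mathcal G$. Call a cut $t$ with $u_t=u_*$ a \emph{regeneration}. By Proposition \ref{markov} the pieces of path between consecutive regenerations after time $0$, which we call \emph{excursions}, are independent and identically distributed. The duration of an edge has an exponential moment by Proposition \ref{tail}, and $\mathcal G$ has finitely many vertices. So the duration of an excursion has an exponential moment too.

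Record at each time the current edge and the position in it. This is a stationary countable Markov chain that determines $\omega_k$. By Proposition \ref{onephase} it is irreducible and aperiodic, and the return time to the atom formed by the last steps of the excursions has an exponential moment. For such a chain the total variation distance to equilibrium after $n$ steps, averaged over the stationary initial state, decays exponentially \cite{NT}. This gives A.

For B replace $f$ and $h$ by their conditional expectations on $\cP^m$, with $m=\lfloor n/4\rfloor$. Then use Davydov's inequality \cite{Da}, which bounds a covariance by $Ca^{1-1/p-1/p'}|f|_p|h|_{p'}$, where $a$ is the supremum of the left side of A over the two $\sigma$-algebras involved.
\end{proof}

By Proposition \ref{atoms} the grid generates, so $T$ is mixing.

\section{Slabs and the free flight}

By Lemma \ref{long}.B every slab is parallel to $\nu^\perp$ for some $\nu\in\mathcal N$. So there are finitely many slabs modulo $\Gamma$, and (\ref{sigma}) makes sense. The next result is a variant of the tail asymptotics conjectured by Dettmann \cite{De} and proved by N\'andori, Sz\'asz and Varj\'u \cite{NSV}. We need it with an error term, so we include a proof. Fourier series were used for free paths in \cite{BGW}. Let $\bar\tau=\int\tau_0\,d\mu$.

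\begin{proposition}\label{slabs} As $t\to\infty$,
$$\int(\tau_0-t)_+\,v_0\otimes v_0\,d\mu=\frac{\bar\tau}t\,\Sigma+O\big(t^{-1-1/(16d)}\big).$$
\end{proposition}
\begin{proof} The flow is the suspension of $T$ under $\tau_0$. So the left side is $\bar\tau$ times the integral of $v\otimes v$, for the normalised volume of $\mathcal Q\times S^{d-1}$, over the set $\mathcal F_t$ of the $(q,v)$ whose segment $q+[0,t]v$ misses the scatterers. The segments that stay in a slab $H$ with unit normal $e$ give
$$|H|\int_{S^{d-1}}\Big(1-\frac{t|\langle v,e\rangle|}{w_H}\Big)_+v\otimes v\,dv=\frac{|H|\,w_H}t\,|B^{d-1}|\,P_H+O(t^{-2})$$
before normalisation. Those that stay in two slabs have measure $O(t^{-2})$. It remains to show that the rest of $\mathcal F_t$ has measure $O(\eta/t)$, where $\eta=t^{-1/(16d)}$.

Let $(q,v)\in\mathcal F_t$ and choose $\nu\in\mathcal N$ with $|\langle v,\nu\rangle|\le C/t$. The vectors $\nu'\in\Gamma^*\setminus\Z\nu$ stay away from $\R\nu$. So the directions that also satisfy $|\langle v,\nu'\rangle|\le t^{-1/4}$ for one of them with $|\nu'|\le\eta^{-2}$ have measure at most $C\eta^{-2d}t^{-5/4}=Ct^{-9/8}$. We discard them.

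We claim that for each point $q'$ of the segment, the hyperplane $q'+\nu^\perp$ contains no point $p$ of depth at least $\eta$ in a scatterer. Otherwise let $\psi$ be the periodisation of $\psi_0((\cdot-p)/\eta)$, where $\psi_0\ge0$ is smooth, supported in the unit ball and equal to $1$ near $0$. Then $\psi$ vanishes on the segment. Average its Fourier series over a subsegment of length $\sqrt t$ that contains $q'$. The frequencies in $\Z\nu$ add up to the mean of $\psi$ over subtori parallel to $\nu^\perp$ that pass within $Ct^{-1/2}$ of $p$. So they contribute at least $\eta^{d-1}/C$. The other frequencies with $|\nu'|\le\eta^{-2}$ contribute at most $Ct^{-1/4}\sum|\hat\psi|\le Ct^{-1/4}$, and the remaining ones at most $C\eta^d$. For large $t$ the average is positive, which proves the claim.

So the segment stays in a slab, parallel to $\nu^\perp$, of the configuration obtained by shrinking each scatterer by $\eta$. There is a bounded number of such slabs. Each is an original slab widened by $2\eta$, or has width at most $2\eta$. By the computation above they add $O(\eta/t)$.
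\end{proof}

Let $\zeta_k$ be the vector from the centre of mass of $O_k$ to that of $O_{k+1}$. It is a function of $\omega_k$, it equals $\tau_kv_k+O(1)$, and its law is symmetric by time reversal. Proposition \ref{slabs} gives $\mu\{\tau_0\ge t\}\le Ct^{-2}$. Moreover $2\int_0^b(\tau-t)_+dt$ equals $\tau^2$ if $\tau\le b$, and is at most $2b\tau$ otherwise. Integrating Proposition \ref{slabs} we get
\begin{equation}\label{moment}
\int_{|\zeta_0|\le b}\zeta_0\otimes\zeta_0\,d\mu=2\bar\tau\,\Sigma\log b+O(1).
\end{equation}

\section{Two long flights}

If there is a slab then $\tau_0\notin L^2$, so even the integrability of $\tau_0\tau_n$ is a question about the dynamics. For $d=2$ estimates of this kind are a central step in \cite{SV,CD}, where they come from a description of the singularity curves and from the growth lemma. We use the directions of the two flights as coordinates instead.

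\begin{proposition}\label{two} For every $\epsilon>0$, $n\ge1$ and $s,t\ge1$
$$\mu\{\tau_0\ge s,\ \tau_n\ge t\}\le C_\epsilon e^{\epsilon n}(st)^{-1-1/(8d)}.$$
In particular $|\tau_0\tau_n|_p\le C_\epsilon e^{\epsilon n}$ for $p=1+1/(16d)$.
\end{proposition}
\begin{proof} We estimate the measure of $\{\tau_{-1}\ge s,\ \tau_n\ge t\}$ for $n\ge0$. Describe $x\in M$ by its incoming line, with direction $u=v_{-1}$ and position $\xi\in u^\perp$. Then $d\mu=\mathrm{const}\cdot d\xi\,du$. By Lemma \ref{long}, on our set
$$u\in S_s,\qquad v_n\in S_t,\qquad c_0^{1/2}\le Cs^{-1/(4d)} .$$
Fix $u$ and a word of length $n$. The map $\xi\mapsto v_n$ is injective by Lemma \ref{shadow}.A, since two trajectories with the same $u$ and $v_n$ have $E_0^-=E_n^+=0$. Varying $\xi$ gives the flat front, so the Jacobian of this map is $J_n\det B_n^+$. Hence the measure we want is at most
$$C|S_s|\,\sup_uZ_n^t(\mathcal S_u),\qquad\mathcal S_u=\{|v_0-u|\le2c_0,\ c_0^{1/2}\le Cs^{-1/(4d)}\}.$$

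Recall that $C_1c_*^{1/2}\le1/2$. By Proposition \ref{count} the part of $\mathcal S_u$ with no strong time in $[1,n]$ contributes at most $Cs^{-1/(4d)}2^{-n}/t$ to $Z_n^t$. On the rest let $a$ and $b$ be the first and the last strong times in $[1,n]$, and split at $a$ and $b$ using (\ref{sub}). Proposition \ref{count} applies to the first and the last pieces, and Proposition \ref{zero} to the middle one. We get
$$\sum_{1\le a\le b\le n}Cs^{-1/(4d)}2^{-a}\cdot C_\epsilon e^{\epsilon(b-a)}\cdot\frac{C2^{-(n-b)}}t\le C_\epsilon e^{\epsilon n}s^{-1/(4d)}t^{-1}.$$
Since $|S_s|\le C/s$, the measure is at most $C_\epsilon e^{\epsilon n}s^{-1-1/(4d)}t^{-1}$. By time reversal the same holds with $s$ and $t$ exchanged. Take the geometric mean of the two bounds.
\end{proof}

\begin{corollary} $\big|\int\zeta_0\otimes\zeta_n\,d\mu\big|\le Ce^{-\gamma n}$ for $n\ge1$.
\end{corollary}
\begin{proof} Truncate both factors at $e^{an}$, with $a>0$ small. The truncated variables have mean zero, and Theorem \ref{mixing}.A applies to them. The error lives on a set of measure at most $Ce^{-2an}$, so it is exponentially small by H\"older's inequality and Proposition \ref{two}.
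\end{proof}

\section{The scaling limit}

For $d=2$ the scale $\sqrt{t\log t}$ was predicted by Bleher \cite{Bl} and established by Sz\'asz and Varj\'u \cite{SV}. The invariance principle is due to Chernov and Dolgopyat \cite{CD}. For $d\ge3$ Sanders \cite{Sa} predicted that free regions of codimension at least two do not destroy normal diffusion, and Dettmann \cite{De} computed the expected contribution of the slabs.

Let $\mathbb V$ be the span of the linear hyperplanes parallel to the slabs. It is $\{0\}$, a hyperplane or $\R^d$. The matrix $\Sigma$ in (\ref{sigma}) is positive definite on $\mathbb V$ and zero on $\mathbb V^\perp$. Let $P$ and $P^\perp$ be the orthogonal projections on $\mathbb V$ and $\mathbb V^\perp$, and
$$A_t=\frac P{\sqrt{t\log t}}+\frac{P^\perp}{\sqrt t}.$$
Denote by $q(t)\in\R^d$ the position of the particle at time $t$.

\begin{theorem}\label{main} Consider any configuration as in Section \ref{setting}. There is a symmetric matrix $\Sigma'$, positive definite on $\mathbb V^\perp$ and zero on $\mathbb V$, with the following property. For every absolutely continuous initial distribution on $\mathcal Q\times S^{d-1}$, the process
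$$A_t\big(q(st)-q(0)\big),\qquad s\in[0,1],$$
converges in law in $C([0,1],\R^d)$, as $t\to\infty$, to the Brownian motion with covariance $\Sigma+\Sigma'$. In particular the diffusion is normal if and only if there is no slab.
\end{theorem}
\begin{proof} We use the excursions from the proof of Theorem \ref{mixing}. Let $\bar R$ be their mean duration. With sums over the times of one excursion, define
$$Y=\sum_k\zeta_k\in\Gamma,\qquad N=\sum_{i\ne j}|\zeta_i||\zeta_j| .$$
By Kac's formula, H\"older's inequality and Proposition \ref{two},
\begin{align*}
\EE N&=2\bar R\sum_{n\ge1}\EE\big(|\zeta_0||\zeta_n|\,1_{\{\text{no regeneration in }(0,n]\}}\big)\\
&\le\sum_{n\ge1}C_\epsilon e^{\epsilon n}e^{-\gamma n}<\infty .
\end{align*}

\noindent{\it Step 1. The values of $Y$ generate $\Gamma$.} Otherwise they lie in a proper subgroup $\Gamma'$ of finite index. By Theorem \ref{mixing} the collision map on $\R^d/\Gamma'$ is ergodic. Give its orbits the marks of their projections to $\R^d/\Gamma$. The marked system is a factor of the product of this map with a Bernoulli shift, so it is ergodic. But the class modulo $\Gamma'$ of the scatterer visited at the regenerations is a nonconstant invariant function. This is a contradiction.

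\noindent{\it Step 2. The covariance.} Let $b=\sqrt t\log\log t$, $\zeta_k^t=\zeta_k1_{\{|\zeta_k|\le b\}}$ and $Y^t=\sum_k\zeta_k^t$. The truncation affects one of the first $Ct$ excursions with probability $O(t/b^2)$, which tends to zero. By Kac's formula and symmetry $\EE Y^t=0$. Since $\EE N<\infty$, (\ref{moment}) gives
$$\EE(Y^t\otimes Y^t)=2\bar R\bar\tau\,\Sigma\log b+O(1).$$
By (\ref{moment}) we also have $P^\perp\zeta_0\in L^2$. So $U=\sum_k|P^\perp\zeta_k|$ is in $L^2$, and $P^\perp Y^t\to P^\perp Y$ in $L^2$. As $2\log b\sim\log t$,
$$t\,\EE(A_tY^t\otimes A_tY^t)\to\bar R\bar\tau(\Sigma+\Sigma'),\qquad\Sigma'=\frac{\EE(P^\perp Y\otimes P^\perp Y)}{\bar R\bar\tau}.$$
By Step 1, $\Sigma'$ is positive definite on $\mathbb V^\perp$.

\noindent{\it Step 3. The Lindeberg condition.} Let $V=\sum_k|\zeta_k^t|$. Then $V^2\le bV+N$, so $V^2\le2N$ whenever $V\ge2b$. For fixed $\epsilon$ and large $t$ we get
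$$\frac1{\log t}\,\EE\big(V^21_{\{V>\epsilon\sqrt{t\log t}\}}\big)\le\frac{2\EE N}{\log t}\to0 .$$
Also $\EE(U^21_{\{U>\epsilon\sqrt t\}})\to0$. Since $W_t=\sum_k|A_t\zeta_k^t|$ is at most $V/\sqrt{t\log t}+U/\sqrt t$,
\begin{equation}\label{lindeberg}
t\,\EE\big(W_t^21_{\{W_t>\epsilon\}}\big)\to0\quad\text{for every }\epsilon>0 .
\end{equation}

\noindent{\it Step 4. Conclusion.} We now have a triangular array of independent, identically distributed, centred vectors $A_tY_i^t$ with convergent total covariance, and it satisfies the Lindeberg condition. By Prokhorov's invariance principle \cite{Pr}, $s\mapsto\sum_{i\le st}A_tY_i^t$ converges to the Brownian motion with covariance $\bar R\bar\tau(\Sigma+\Sigma')$. During an untruncated excursion $A_tq$ moves by at most $W_t+O(t^{-1/2})$. By (\ref{lindeberg}) the maximum of this over $Ct$ excursions tends to zero in probability. By Birkhoff's theorem the number of regenerations up to time $t$ is asymptotic to $t/(\bar R\bar\tau)$ almost surely. This proves the convergence when the particle starts with law $\mu$.

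Our process, as a function of $x\in M$, changes by a quantity that tends to zero in probability when $x$ is replaced by $Tx$. For such functions over an ergodic map, convergence in law under $\mu$ implies convergence under every absolutely continuous probability \cite[Theorem 1]{Zw}. Finally, if the initial distribution on $\mathcal Q\times S^{d-1}$ is absolutely continuous then so is the law of the first collision, and the first flight is negligible.
\end{proof}

\begin{corollary} If $d\ge3$, almost every orbit hits each scatterer only finitely many times.
\end{corollary}
\begin{proof} By Step 1 the random walk with steps $Y_i$ is genuinely $d$-dimensional. So it is transient and its Green function is bounded \cite[Section 8]{Sp}. Each excursion is independent of the previous ones. Hence the expected number of collisions with a given scatterer after the first regeneration is at most $\bar R$ times this bound.
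\end{proof}

\Part{V. COMPARING $\cB^s_p$ WITH OTHER FUNCTION SPACES.}

\section{H\"older and Besov observables}

The spaces $\cB^s_p$ are defined through the dynamics. They contain the observables that are usually considered for billiards, and many unbounded ones.

\begin{proposition} Let $1\le p<\infty$ and $0<\sigma<1$. There is $s>0$ such that $\cB^s_p$ contains
\begin{itemize}
\item[A.] the bounded functions that are $\sigma$-H\"older on each set $\{\omega_0=\mathrm{const}\}$, with a uniform constant,
\item[B.] the restrictions to $M$ of the functions in the classical Besov space $B^\sigma_{p,\infty}$ of the compact manifold $\partial\mathcal Q\times S^{d-1}$.
\end{itemize}
Both inclusions are continuous.
\end{proposition}
\begin{proof} Let $f$ be as in A, with norm one. By Proposition \ref{atoms}, $|f-\EE(f\mid\cP^m)|\le e^{-\sigma\beta m}$ outside a set of measure $Ce^{-\beta m/2}$. This proves A. In the same way $|f-\EE(f\mid\cP^m)|_p\le Ce^{-\beta m/(2p)}|f|_{\mathrm{Lip}}$ for Lipschitz $f$.

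If $f$ has norm one in $B^\sigma_{p,\infty}$, its mollification at scale $r$ satisfies $|f-f_r|_p\le Cr^\sigma$ and $|f_r|_{\mathrm{Lip}}\le Cr^{-2d}$. The density of $\mu$ is bounded, so
$$|f-\EE(f\mid\cP^m)|_p\le Cr^\sigma+Cr^{-2d}e^{-\beta m/(2p)} .$$
Take $r=e^{-\beta m/(8dp)}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara. \emph{Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.

\bibitem{AS} A. Arbieto and D. Smania. Transfer operators and atomic decomposition. arXiv:1903.06943.

\bibitem{BBT} P. Bachurin, P. B\'alint and I. P. T\'oth. Local ergodicity for systems with growth properties including multi-dimensional dispersing billiards. \emph{Israel J. Math.} 167, 2008.

\bibitem{BCST02} P. B\'alint, N. Chernov, D. Sz\'asz and I. P. T\'oth. Multi-dimensional semi-dispersing billiards: singularities and the fundamental theorem. \emph{Ann. Henri Poincar\'e} 3, 2002.

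\bibitem{BCST03} P. B\'alint, N. Chernov, D. Sz\'asz and I. P. T\'oth. Geometry of multi-dimensional dispersing billiards. \emph{Ast\'erisque} 286, 2003.

\bibitem{BT08} P. B\'alint and I. P. T\'oth. Exponential decay of correlations in multi-dimensional dispersing billiards. \emph{Ann. Henri Poincar\'e} 9, 2008.

\bibitem{BT12} P. B\'alint and I. P. T\'oth. Example for exponential growth of complexity in a finite horizon multi-dimensional dispersing billiard. \emph{Nonlinearity} 25, 2012.

\bibitem{Be} H. Berbee. Chains with infinite connections: uniqueness and Markov representation. \emph{Probab. Theory Related Fields} 76, 1987.

\bibitem{Bl} P. M. Bleher. Statistical properties of two-dimensional periodic Lorentz gas with infinite horizon. \emph{J. Stat. Phys.} 66, 1992.

\bibitem{BGW} J. Bourgain, F. Golse and B. Wennberg. On the distribution of free path lengths for the periodic Lorentz gas. \emph{Comm. Math. Phys.} 190, 1998.

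\bibitem{BS} L. A. Bunimovich and Ya. G. Sinai. Statistical properties of Lorentz gas with periodic configuration of scatterers. \emph{Comm. Math. Phys.} 78, 1981.

\bibitem{BFK} D. Burago, S. Ferleger and A. Kononenko. A geometric approach to semi-dispersing billiards. \emph{Ergodic Theory Dynam. Systems} 18, 1998.

\bibitem{BM} J. Buzzi and V. Maume-Deschamps. Decay of correlations for piecewise invertible maps in higher dimensions. \emph{Israel J. Math.} 131, 2002.

\bibitem{Ch99} N. Chernov. Decay of correlations and dispersing billiards. \emph{J. Stat. Phys.} 94, 1999.

\bibitem{CD} N. Chernov and D. Dolgopyat. Anomalous current in periodic Lorentz gases with infinite horizon. \emph{Russian Math. Surveys} 64, 2009.

\bibitem{Da} Yu. A. Davydov. Convergence of distributions generated by stationary stochastic processes. \emph{Theory Probab. Appl.} 13, 1968.

\bibitem{DL} M. F. Demers and C. Liverani. Recent progress in the application of transfer operators to dispersing billiards. arXiv:2606.10155.

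\bibitem{De} C. P. Dettmann. New horizons in multidimensional diffusion: the Lorentz gas and the Riemann hypothesis. \emph{J. Stat. Phys.} 146, 2012.

\bibitem{La} S. P. Lalley. Regenerative representation for one-dimensional Gibbs states. \emph{Ann. Probab.} 14, 1986.

\bibitem{LW} C. Liverani and M. P. Wojtkowski. Ergodicity in Hamiltonian systems. \emph{Dynamics Reported} 4, 1995.

\bibitem{MT} J. Marklof and B. T\'oth. Superdiffusion in the periodic Lorentz gas. \emph{Comm. Math. Phys.} 347, 2016.

\bibitem{NSV} P. N\'andori, D. Sz\'asz and T. Varj\'u. Tail asymptotics of free path lengths for the periodic Lorentz process: on Dettmann's geometric conjectures. \emph{Comm. Math. Phys.} 331, 2014.

\bibitem{NT} E. Nummelin and P. Tuominen. Geometric ergodicity of Harris recurrent Markov chains with applications to renewal theory. \emph{Stochastic Process. Appl.} 12, 1982.

\bibitem{Pr} Yu. V. Prokhorov. Convergence of random processes and limit theorems in probability theory. \emph{Theory Probab. Appl.} 1, 1956.

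\bibitem{Sa} D. P. Sanders. Normal diffusion in crystal structures and higher-dimensional billiard models with gaps. \emph{Phys. Rev. E} 78, 060101(R), 2008.

\bibitem{SC} Ya. G. Sinai and N. Chernov. Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls. \emph{Russian Math. Surveys} 42, 1987.

\bibitem{Sm} D. Smania. Transfer operators, atomic decomposition and the Bestiary. arXiv:1903.06976.

\bibitem{Sp} F. Spitzer. \emph{Principles of random walk}. Second edition, Springer, 1976.

\bibitem{Sz} D. Sz\'asz. Multidimensional hyperbolic billiards. arXiv:1701.02955.

\bibitem{SV} D. Sz\'asz and T. Varj\'u. Limit laws and recurrence for the planar Lorentz process with infinite horizon. \emph{J. Stat. Phys.} 129, 2007.

\bibitem{Yo} L.-S. Young. Statistical properties of dynamical systems with some hyperbolicity. \emph{Ann. of Math.} 147, 1998.

\bibitem{Zw} R. Zweim\"uller. Mixing limit theorems for ergodic transformations. \emph{J. Theoret. Probab.} 20, 2007.

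\end{thebibliography}

\end{document}
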